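\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theor}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newcommand{\Hom}{\operatorname{RHom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\thick}{\operatorname{thick}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}

\title[Recovering a group from string topology]{Recovering a group from the string topology of its classifying space}
\author{Claude}
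\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a finite $p$-group or a compact connected Lie group. At the chain level, the string topology of $BG$ is modelled by the Hochschild cochains of the algebra $S_*(G)$ of singular chains. We prove that over a field, of characteristic $p$ in the first case, this $E_2$-algebra determines $S_*(G)$. Thus closed strings determine open strings. We also classify the categories of branes on which it acts. Over the integers, the chain level product alone determines every finite nilpotent group among all finite groups. Finally, we show that the free loop space of a simply connected space $X$ of finite type has finitely generated mod $p$ cohomology if and only if $H_*(\Omega X;\F_p)$ is finite dimensional.
\end{abstract}

\maketitle

\noindent{\bf AMS Classification}: 55P50, 16E40, 55R35, 20C05, 55P35

\vspace{2mm}\noindent{\bf Key words}: string topology, Hochschild cochains, free loop space, branes, isomorphism problem

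\vspace{5mm}
\centerline{\bf Introduction}
\vspace{2mm}

Let $G$ be a finite group, or a connected topological group with finite dimensional homology. Chataur and Menichi \cite{CM} showed that surfaces operate on the homology of the free loop space $\cL BG$. The algebraic side of their theory is the Hochschild cohomology $HH^*(S_*(G),S_*(G))$. It is isomorphic to $H^{*+d}(\cL BG)$ when $G$ is finite, with $d=0$, or a compact connected Lie group of dimension $d$. The operations were later extended by Hepworth and Lahtinen \cite{HL}, computed by Kuribayashi and Menichi \cite{KM}, and applied to finite groups of Lie type by Grodal and Lahtinen \cite{GL}.

These works start from a group and study its strings. Here we ask the inverse question: how much of $G$ does the string topology of $BG$ remember?

In the language of field theories \cite{Co,BCT}, an algebra $A$ describes open strings and its modules are the branes. The Hochschild complex of $A$ describes closed strings. Keller \cite{Ke} proved that this complex, with its higher structure, depends only on the derived category of $A$. There is no converse in general: the path algebra of any finite tree has the same Hochschild complex as the ground field. Converses are known in semisimple settings, by work of Moore and Segal \cite{MS} and of Kong and Runkel \cite{KR}. Our main theorem is a converse for the algebras $S_*(G)$, which are far from semisimple. It uses only the genus zero part of the theory.

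The starting point is that the diagonal bimodule of $S_*(G)$ builds the free bimodule in finitely many steps. Conditions of this kind come from the proxy-smallness of Dwyer, Greenlees and Iyengar \cite{DGI}, and have been used to characterize complete intersections \cite{BGS,BILP}. We use this one to locate the perfect bimodules inside the modules over the Hochschild complex, in terms that do not mention $G$.

\section{Plan of the paper and Results}

For a dg algebra $A$ over $k$, we write $\cZ(A)$ for its Hochschild cochains, an $E_2$-algebra over $k$. We call $\cZ(S_*(G))$ the {\it closed string algebra} of $BG$. We work throughout with this Hochschild model. Its comparison with the geometric product, conjectured in \cite{CM} for Lie groups, is neither used nor addressed.

\medskip\noindent{\bf Section 2} collects facts on local dg algebras and on local systems.

\medskip\noindent{\bf Sections 3, 4 and 5.} We recover the category of bimodules from the closed string algebra, first as a category and then as a monoidal category. This gives the following result.

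\medskip\noindent{\bf Main Theorem.} (Theorem~\ref{main}) {\it Let $k$ be a field. Let each of $G$ and $H$ be

(1) a finite $p$-group, where $p$ is the characteristic of $k$, or

(2) a connected topological group with finite dimensional homology over $k$.

\noindent Then the closed string algebras of $BG$ and $BH$ are equivalent as $E_2$-algebras if and only if the dg algebras $S_*(G;k)$ and $S_*(H;k)$ are quasi-isomorphic. Every equivalence of the former is induced by one of the latter.}

\medskip
The product alone determines $S_*(G\times G)$, and this also holds over $\Z_p$ (Theorem~\ref{assoc}). We then classify the possible open sectors. Every proper category of branes for the closed string algebra of $BG$ is the tensor product of the local systems on $BG$ with a category of multiplicities (Theorem~\ref{branes}).

\medskip\noindent{\bf Section 6.} For nilpotent groups, integral string topology is a complete invariant.

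\medskip\noindent{\bf Theorem.} (Theorem~\ref{nilpotent}) {\it Let $G$ be a finite nilpotent group and let $H$ be any finite group. If the Hochschild cochains of $\Z G$ and $\Z H$ are quasi-isomorphic as dg rings, then $G\cong H$.}

\medskip
We also show that a block of an arbitrary finite group has the closed string algebra of a $p$-group $P$ only if it is Morita equivalent to $kP$ (Theorem~\ref{blocks}). We do not know whether the closed string algebra determines the derived category of every block.

\medskip\noindent{\bf Section 7} treats a second inverse problem and is independent of Sections 2 to 6. It shows that hypothesis (2), which is the hypothesis of \cite{CM}, can be read off from the cohomology ring of the free loop space.

\medskip\noindent{\bf Theorem.} (Theorem~\ref{converse}) {\it Let $X$ be a simply connected space with mod $p$ homology of finite type. The algebra $H^*(\cL X;\F_p)$ is finitely generated if and only if $H_*(\Omega X;\F_p)$ is finite dimensional.}

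\medskip
This is a topological counterpart, in characteristic $p$, of the theorems of Dupont and Vigu\'e-Poirrier \cite{DV} and of Avramov and Iyengar \cite{AI} on finite generation of Hochschild homology algebras. The Appendix contains a lemma used in its proof.

\section{Local algebras and local systems}

\subsection{Conventions}
The ground ring $k$ is a field or the ring $\Z_p$, and $\kappa$ is its residue field. Tensor products are derived and $M^\vee=\Hom_k(M,k)$. The shift $M[n]$ raises homological degrees by $n$. An equivalence of dg algebras is a chain of quasi-isomorphisms.

We write $D(A)$ for the $k$-linear $\infty$-category of left $A$-modules and $\Perf(A)$ for its compact objects. We write $\thick(M)$ for the smallest subcategory containing $M$ and closed under shifts, cones and retracts. A module has {\it finite length} if its total homology has finite length over $k$. We set $A^e=A\otimes A^{op}$.

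\subsection{Local algebras}
\begin{defin}
A dg algebra $A$ is {\it local} if $H_*(A)$ is a finitely generated $k$-module which vanishes in negative degrees, and $H_0(A)$ is a local ring with residue field $\kappa$.
\end{defin}

If $A$ is local, so are $A^{op}$ and $A^e$.

\begin{lem}\label{nakayama}
Let $A$ be local. Let $M$ be a non-zero $A$-module whose homology is bounded below and finitely generated in each degree.

i) If $a$ is the lowest degree of $H_*(\kappa\otimes_AM)$, there is a map $A[a]\to M$ which stays non-zero after applying $\kappa\otimes_A-$.

ii) The module $M$ is built from shifts of $A$, with one cell for each element of a basis of $H_*(\kappa\otimes_AM)$ and finitely many cells in each degree. In particular, $M$ is perfect if $\kappa\otimes_AM$ has finite length.
\end{lem}
\begin{proof}
Let $a$ be the lowest degree of $H_*(M)$. Then $H_a(\kappa\otimes_AM)$ is the quotient of $H_a(M)$ by the maximal ideal of $H_0(A)$. It is non-zero by Nakayama's lemma, and the lower homology vanishes. Lift a basis to a map $A^n[a]\to M$. This proves i). The cone $M'$ satisfies the same finiteness conditions, and $H_*(\kappa\otimes_AM')=H_{>a}(\kappa\otimes_AM)$. So $M'$ is zero or starts in a degree greater than $a$. Iterating gives ii).
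\end{proof}

For ordinary local rings the next lemma is due to Rouquier and Zimmermann \cite{RZ} and to Yekutieli \cite{Ye}.

\begin{lem}\label{local}
Let $A$ and $B$ be local. A $k$-linear equivalence $\Perf(A)\simeq\Perf(B)$ sends $A$ to a shift of $B$. In particular, $A$ and $B$ are equivalent dg algebras.
\end{lem}
\begin{proof}
Let $P$ be the image of $A$. Let $a\leq b$ be the extreme degrees of the homology of $V=\kappa\otimes_BP$. Apply Lemma~\ref{nakayama} i) to $P$ and to the right module $\Hom_B(P,B)$. We obtain maps $B[a]\to P$ and $P\to B[b]$ which stay non-zero over $\kappa$. The composite
$$P\to B[b]\to P[b-a]$$
becomes $V\to\kappa[b]\to V[b-a]$, a surjection followed by an injection in homology. So it is non-zero. But $\Hom_B(P,P)\simeq A^{op}$ has no homology in negative degrees, hence $a=b$. By Lemma~\ref{nakayama} ii), $P\simeq B^n[a]$. Since $H_0(A)$ is local, $n=1$.
\end{proof}

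\subsection{Local systems}\label{locsys}
\begin{defin}
A topological group $G$ is {\it admissible} over $k$ if $H_*(G;k)$ is a finitely generated $k$-module and $\pi_0(G)$ is a $p$-group, where $p$ is the characteristic of $\kappa$. In characteristic zero we require $G$ to be connected.
\end{defin}

Both cases of the Main Theorem are admissible, and so are products of admissible groups. Let $G$ be admissible and $A=S_*(G;k)$. Then $A$ is local. The category $D(A)$ is that of local systems of complexes on $BG$. It is symmetric monoidal for the diagonal action, with unit $k$. We use three standard facts.

(P1) For a local system $M$, we have $A\otimes M\simeq A\otimes M_0$, where $M_0$ is $M$ with the trivial action. So if $M_0$ is perfect over $k$, the functor $-\otimes M$ preserves $\Perf(A)$.

(P2) Inversion identifies $A^e$ with $S_*(G\times G)$. Induction $\Delta_!$ along the diagonal $\Delta:G\to G\times G$ is left adjoint to restriction $\Delta^*$. It sends $k$ to the diagonal bimodule $A$, and the free module $A$ to the free bimodule $A^e$.

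(P3) The finite dimensional Hopf algebra $H_*(G;\kappa)$ is Frobenius (\cite[Chapter V]{Sw}, \cite[Section 8]{CM}). Hence the $\kappa$-dual of $A\otimes\kappa$ is a free module of rank one over $A\otimes\kappa$, up to shift. Therefore $\Hom_A(k,A\otimes\kappa)$ is a shift of $\kappa$.

\section{The closed string algebra and its finite modules}

Let $\cB(A)=D(A^e)$ be the category of bimodules. It is monoidal for $\otimes_A$. The algebra
$$\cZ(A)=\Hom_{A^e}(A,A)$$
is the endomorphism algebra of its unit, and this defines its $E_2$-structure \cite[Section 5.3]{HA}. The underlying dg algebra is the Hochschild complex with the cup product.

Set $Z=\cZ(A)$ and let $\Mod(Z)$ be the category of right $Z$-modules. The functor
$$\Psi=-\otimes_ZA:\Mod(Z)\longrightarrow\cB(A)$$
restricts to an equivalence between the perfect $Z$-modules and $\thick(A)$. Its inverse there is $\Hom_{A^e}(A,-)$.

\begin{defin}
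We denote by $\cF(Z)$ the category of perfect right $Z$-modules of finite length.
\end{defin}

This category depends only on the dg algebra $Z$.

\begin{proposition}\label{key}
Let $G$ be admissible and $A=S_*(G;k)$. Then $\Psi$ is an equivalence from $\cF(Z)$ to the category of perfect $A^e$-modules of finite length. In particular, $\cF(Z)\simeq\Perf(A^e)$ when $k$ is a field.
\end{proposition}
\begin{proof}
We must show that a bimodule $N$ is perfect of finite length if and only if it lies in $\thick(A)$ and $\Hom_{A^e}(A,N)$ has finite length.

Suppose that $N$ is perfect of finite length. Then $N\in\thick(A^e\otimes\kappa)$. This is clear over a field. Over $\Z_p$, some $p^n$ kills the identity of $N$, so $N$ is a retract of $N\otimes\Z/p^n$, which is built from $N\otimes\kappa$. It is therefore enough to treat $N=A^e\otimes\kappa$.

The local system $A\otimes\kappa$ has finite length, and $\kappa$ is the only simple $H_0(A)$-module. Its Postnikov filtration shows that it lies in $\thick(\kappa)\subset\thick(k)$. Applying $\Delta_!$ and (P2), we find $A^e\otimes\kappa\in\thick(A)$. By (P1) and (P2),
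$$\Hom_{A^e}(A,A^e\otimes\kappa)\simeq\Hom_A(k,\Delta^*A^e\otimes\kappa)\simeq\Hom_A(k,A\otimes\kappa)\otimes A_0.$$
This has finite length by (P3).

Conversely, suppose that $N\in\thick(A)$ and that $\Hom_{A^e}(A,N)$ has finite length. Then $N$ is perfect over $k$, and $\Hom_{A^e}(N,N)$ has finite length. Over $\Z_p$ the identity of $N$ is thus torsion, so in all cases $N$ has finite length.

View $N$ as a local system on $B(G\times G)$ and put $M=N^\vee\otimes N$. Since $M\simeq M^\vee$,
$$\Hom_{A^e}(N,N)\simeq\Hom_{A^e}(k,M)\simeq(k\otimes_{A^e}M)^\vee.$$
The homology of $k\otimes_{A^e}M$ is finitely generated in each degree by Lemma~\ref{nakayama}, and its dual has bounded homology. So it is bounded, and $\kappa\otimes_{A^e}M$ has finite length. By Lemma~\ref{nakayama}, $M$ is perfect. By (P1) for $G\times G$, so is $N\otimes M=N\otimes N^\vee\otimes N$. Finally, $N$ is dualizable, hence a retract of $N\otimes N^\vee\otimes N$.
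\end{proof}

\section{The monoidal structure}

In this section $k$ is a field. Monoidal categories are presentable and $k$-linear, and monoidal functors are $k$-linear and preserve colimits. We use the following results of Lurie \cite{HA}.

(L1) The modules over an $E_2$-algebra $Z$ form a monoidal category. Monoidal functors $\Mod(Z)\to\cB(B)$ correspond to morphisms of $E_2$-algebras $Z\to\cZ(B)$ \cite[Section 4.8.5]{HA}. In particular, $\Psi$ is monoidal.

(L2) If a monoidal functor is a localization, any monoidal functor which kills its kernel factors uniquely through it \cite[Sections 2.2.1 and 4.1.7]{HA}.

(L3) An algebra object of $\cB(A)$ is a $k$-algebra $E$ with a morphism $A\to E$. Its right modules in $\cB(A)$ are the $A$-$E$-bimodules, and its left modules in $D(A)$ are the $E$-modules \cite[Sections 3.4.1 and 4.4.1]{HA}.

(L4) The category $\cB(A)\simeq D(A)\otimes D(A^{op})$ is the category of $k$-linear colimit preserving endofunctors of $D(A)$. If $e$ is an algebra in a monoidal category $\mathcal C$ acting on $\mathcal V$, then $\operatorname{LMod}_e(\mathcal C)\otimes_{\mathcal C}\mathcal V\simeq\operatorname{LMod}_e(\mathcal V)$ \cite[Section 4.8.4]{HA}.

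\subsection{Bimodules as a localization}
Let $\cT\subset\Mod(Z)$ be the localizing subcategory generated by $\cF(Z)$. Let $\cN$ be the category of modules $N$ such that $\Hom_Z(F,N)=0$ for all $F\in\cF(Z)$. Both depend only on $Z$.

\begin{proposition}\label{quotient}
Let $G$ be admissible and $A=S_*(G;k)$. The monoidal functor $\Psi$ is a localization with kernel $\cN$, and it restricts to an equivalence $\cT\simeq\cB(A)$.
\end{proposition}
\begin{proof}
Let $F\in\cF(Z)$. By Proposition~\ref{key}, both $F$ and $\Psi F$ are compact. So both sides of
$$\Hom_Z(F,M)\longrightarrow\Hom_{A^e}(\Psi F,\Psi M)$$
preserve colimits in $M$. The map is an equivalence for $M=Z$, hence for all $M$. Taking colimits in $F$, it is an equivalence for all $F\in\cT$.

Thus $\Psi$ is fully faithful on $\cT$. Its image is localizing and contains $A^e$, so $\cT\simeq\cB(A)$. The displayed equivalence says that the inverse $\cB(A)\simeq\cT\subset\Mod(Z)$ is a fully faithful left adjoint of $\Psi$. So $\Psi$ is a localization. It also shows that $\Psi M=0$ if and only if $M\in\cN$.
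\end{proof}

\subsection{A Skolem--Noether lemma}
For a local algebra $A$, the augmentation $A\to k$ defines an algebra object of $\cB(A)$. We denote it by $e_A$.

\begin{lem}\label{skolem}
Let $A$ and $A'$ be local. Every monoidal equivalence $\Phi:\cB(A)\to\cB(A')$ is induced by an equivalence of dg algebras $A\simeq A'$.
\end{lem}
\begin{proof}
By Lemma~\ref{local}, $\Phi(A^e)$ is a shift of $A'^e$. Since $N\simeq\Hom_{A^e}(A^e,N)$ as a complex, $\Phi$ preserves the total dimension of homology. By (L3), $\Phi(e_A)$ is then a $k$-algebra with one dimensional homology, so it is $k$. Passing to right modules over $e_A$ and $\Phi(e_A)$, we obtain a $k$-linear equivalence $T:D(A)\to D(A')$.

This equivalence is compatible, through $\Phi$, with the left actions of $\cB(A)$ and $\cB(A')$. By (L4), $\Phi$ is conjugation by $T$. Shifting $T$ does not change this. So by Lemma~\ref{local} we may assume that $T(A)=A'$, and $T$ is then induced by an equivalence of algebras.
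\end{proof}

\section{Results for topological groups}

\subsection{Main Theorem}
\begin{theor}\label{main}
Let $k$ be a field and let $G$ and $H$ be admissible over $k$. Every equivalence of $E_2$-algebras $\varphi:\cZ(S_*(G))\to\cZ(S_*(H))$ is induced by an equivalence of dg algebras $S_*(G)\simeq S_*(H)$. Conversely, equivalent dg algebras have equivalent closed string algebras.
\end{theor}
\begin{proof}
The converse is clear from the definition. By (L1), $\varphi$ induces a monoidal equivalence between the categories of modules. It preserves $\cF$, and therefore $\cN$. By Proposition~\ref{quotient} and (L2), it descends to a monoidal equivalence $\Phi:\cB(S_*(G))\to\cB(S_*(H))$. On the endomorphisms of the unit, $\Phi$ induces $\varphi$. Now apply Lemma~\ref{skolem}.
\end{proof}

\begin{cor}
Over a field, the closed string algebra of an admissible group $G$ determines the Pontryagin ring $H_*(G)$ and the dg algebra $S^*(BG)$.
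\end{cor}
\begin{proof}
The algebra $S^*(BG)$ is the endomorphism algebra of $k$, the unique simple module of the local algebra $S_*(G)$.
\end{proof}

\begin{rem}
One cannot expect to recover a Lie group itself. Over $\mathbb Q$, the chains on $SU(2)\times SU(4)$ and on $SU(3)\times Sp(2)$ are both equivalent to an exterior algebra on generators of degrees $3,3,5,7$. The condition on $\pi_0$ is also needed. Over $\mathbb C$, the groups $\Z/3$ and $\Sigma_3$ both have closed string algebra $\mathbb C^3$.
\end{rem}

\subsection{The associative structure}
\begin{theor}\label{assoc}
Let $k$ be a field or $\Z_p$, and let $G$ and $H$ be admissible over $k$. If $\cZ(S_*(G))$ and $\cZ(S_*(H))$ are equivalent as dg $k$-algebras, then so are $S_*(G\times G)$ and $S_*(H\times H)$.
\end{theor}
\begin{proof}
Let $A=S_*(G)$ and $Z=\cZ(A)$. By Lemma~\ref{local}, it suffices to recover the $k$-linear category $\Perf(A^e)$ from $Z$. Over a field, this is Proposition~\ref{key}.

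Let $k=\Z_p$. By Proposition~\ref{key}, the Ind-completion of $\cF(Z)$ is the localizing subcategory of $D(A^e)$ generated by $A^e\otimes\F_p$, that is, the category of $p$-power torsion modules. Derived completion identifies it $k$-linearly with the category of $p$-complete modules \cite{DG}. We claim that $\Perf(A^e)$ consists of the complete modules $N$ such that $N\otimes\F_p$ is compact in this category, that is, perfect of finite length.

A perfect module has finitely generated homology, so it is complete and has this property. Conversely, let $N$ be complete with $N\otimes\F_p$ perfect. The homology of $N$ is finitely generated over $\Z_p$, by Nakayama's lemma for complete complexes. The complex $\kappa\otimes_{A^e}N$ is a retract of $\kappa\otimes_{A^e}(N\otimes\F_p)$, so it has finite length. By Lemma~\ref{nakayama}, $N$ is perfect.
\end{proof}

\subsection{Classification of branes}
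An open sector for the closed string algebra $Z$ gives, in genus zero, an algebra $B$ and a morphism of $E_2$-algebras $Z\to\cZ(B)$. We now determine all such pairs with $B$ proper, up to Morita equivalence. The statement has the form of the double centralizer theorem for Azumaya algebras (compare \cite{To}).

\begin{theor}\label{branes}
Let $k$ be a field, let $G$ be admissible and let $A=S_*(G)$. Let $B$ be a dg algebra with finite dimensional homology and let $\cZ(A)\to\cZ(B)$ be a morphism of $E_2$-algebras.

i) The monoidal functor $\Mod(\cZ(A))\to\cB(B)$ factors through a monoidal functor $\Theta:\cB(A)\to\cB(B)$.

ii) There are a dg algebra $E$ with finite dimensional homology and an equivalence $D(B)\simeq D(A\otimes E)$ under which $\cB(A)$, and hence $\cZ(A)$, acts through the first factor.
\end{theor}
\begin{proof}
i) The algebra $H^*(BG;k)$ is finitely generated. This is the theorem of Dwyer and Wilkerson \cite{DW} in characteristic $p$, and is classical in characteristic zero. Since $\Delta^*A\in\thick(k)$, the cohomology of $Z=\cZ(A)\simeq\Hom_A(k,\Delta^*A)$ is a finitely generated module over it.

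Let $x_1,\dots,x_r\in H^{>0}(Z)$ be the images of generators of $H^*(BG;k)$. Let $Z/x_i$ be the cone of $x_i$, and let $K=Z/x_1\otimes_Z\dots\otimes_ZZ/x_r$. This module is perfect. Its homology is finitely generated and is killed by a power of each $x_i$. So $K\in\cF(Z)$.

Let $N\in\cN$. Since $\Mod(Z)$ is generated by its unit, $N\otimes_ZK$ lies in $\cT$. It is killed by $\Psi$, so it is zero by Proposition~\ref{quotient}.

Write $M\cdot V$ for the action of $M\in\Mod(Z)$ on $V\in D(B)$. If $V$ has finite length, the telescope of $x_i$ on $V$ vanishes for degree reasons. So $V$ lies in the localizing subcategory generated by $(Z/x_i)\cdot V$, which again has finite length. By induction, $B$ lies in the localizing subcategory generated by $K\cdot B$. As $N\cdot(K\cdot B)=0$, we get $N\cdot B=0$. Thus $N$ goes to zero in $\cB(B)$, and (L2) gives $\Theta$.

ii) Let $E=\Theta(e_A)$. The left $e_A$-modules in $\cB(A)$ form the category $D(A^{op})$. Using (L4) and (L3), we obtain equivalences of left $\cB(A)$-modules
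\begin{align*}
D(B)&\simeq\cB(A)\otimes_{\cB(A)}D(B)\simeq D(A)\otimes\big(D(A^{op})\otimes_{\cB(A)}D(B)\big)\\
&\simeq D(A)\otimes\operatorname{LMod}_{e_A}(D(B))\simeq D(A)\otimes D(E).
\end{align*}
So $(A\otimes E)^{op}$ is the endomorphism algebra of a perfect $B$-module. Its homology, and hence that of $E$, is finite dimensional.
\end{proof}

\section{The case of finite groups}

\subsection{Integral coefficients}
We use two theorems of representation theory.

Roggenkamp and Scott \cite{RS} proved that two finite $p$-groups with isomorphic group algebras over $\Z_p$ are isomorphic.

Bessenrodt and Zhang \cite{BZ} proved that a finite group is nilpotent if, for all distinct prime divisors $p$ and $q$ of its order, the principal $p$-block and the principal $q$-block share only the trivial character. We need this second theorem only because $H$ is not assumed to be nilpotent below.

\begin{theor}\label{nilpotent}
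Let $G$ be a finite nilpotent group and let $H$ be a finite group. If $\cZ(\Z G)$ and $\cZ(\Z H)$ are equivalent as dg rings, then $G\cong H$.
\end{theor}
\begin{proof}
Taking $H^0$, the centers of $\Z G$ and $\Z H$ are isomorphic rings. The irreducible characters of a group correspond to the ring homomorphisms from this center to the algebraic integers. Two of them lie in the same $p$-block if and only if they are congruent modulo a fixed prime above $p$. So there is a bijection between the characters of $G$ and those of $H$ which preserves $p$-blocks for every $p$.

In the nilpotent group $G$, a $p$-block consists of the characters with a given factor on the $p$-complement. Hence, for $p\neq q$, a $p$-block and a $q$-block share at most one character. The same then holds for $H$, so $H$ is nilpotent.

Fix $p$ and write $G=P\times P'$ and $H=Q\times Q'$, where $P$ and $Q$ are the Sylow $p$-subgroups. The Hochschild complex of $\Z G$ is free of finite rank in each degree, so $\cZ(\Z G)\otimes\Z_p=\cZ(\Z_pG)$. We have
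$$\Z_pG\cong\prod_iM_{n_i}(\mathcal O_iP),$$
where the $\mathcal O_i$ are finite unramified extensions of $\Z_p$. The trivial representation of $P'$ gives a factor with $\mathcal O_i=\Z_p$.

The dg algebra $\cZ(\Z_pG)$ splits accordingly. The ring $H^0$ of its $i$-th factor is local, with the same residue field as $\mathcal O_i$. By Morita invariance, every factor with residue field $\F_p$ is equivalent to $\cZ(\Z_pP)$. The same description holds for $H$, and an equivalence matches the factors. Therefore $\cZ(\Z_pP)\simeq\cZ(\Z_pQ)$.

By Theorem~\ref{assoc}, $\Z_p[P\times P]\cong\Z_p[Q\times Q]$. By the theorem of Roggenkamp and Scott, $P\times P\cong Q\times Q$. By the Krull--Remak--Schmidt theorem, $P\cong Q$. This holds for all $p$, so $G\cong H$.
\end{proof}

\subsection{Modular coefficients}
For finite groups, Theorem~\ref{main} turns the modular isomorphism problem into a problem on closed strings.

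\begin{cor}
Two finite $p$-groups have isomorphic group algebras over $\F_p$ if and only if their closed string algebras over $\F_p$ are equivalent as $E_2$-algebras.
\end{cor}

Garc\'ia-Lucas, Margolis and del R\'io \cite{GMR} found non-isomorphic $2$-groups with isomorphic group algebras over $\F_2$. These groups have the same closed string algebra modulo $2$. By Theorem~\ref{nilpotent}, their integral closed string algebras differ.

In the next theorem only one of the two algebras is assumed to be local.

\begin{theor}\label{blocks}
Let $k$ be an algebraically closed field of characteristic $p$. Let $P$ be a finite $p$-group and let $B$ be a block of $kH$, for any finite group $H$. Then $\cZ(B)$ and $\cZ(kP)$ are equivalent as $E_2$-algebras if and only if $B$ is Morita equivalent to $kP$.
\end{theor}
\begin{proof}
Morita equivalent algebras have equivalent categories of bimodules, which gives one implication. For the other, set $A=kP$ and apply Theorem~\ref{branes} to the given equivalence. The functor $\Theta$ restricts to an equivalence $\thick(A)\simeq\thick(B)$. By Proposition~\ref{key}, $A^e\in\thick(A)$. Let $F=\Theta(A^e)$.

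Then $F$ is a bounded complex of finite dimensional $k[H\times H]$-modules, and $\Ext^*(F,F)$ is finite dimensional. For a simple module $S$, Evens' theorem \cite[Chapter 4]{Be} says that $\Ext^*(F,S)$ is finitely generated over $H^*(H\times H;k)$. This ring acts through $\Ext^*(F,F)$. So $\Ext^*(F,S)$ is finite dimensional for every $S$, and $F$ is perfect.

By Theorem~\ref{branes} ii), $\cB(B)\simeq D(A^e\otimes E^e)$, and $F$ corresponds to $A^e\otimes E$. It follows that $E$ is a perfect $E^e$-module. Since $\Theta$ is fully faithful on $A^e$, we also have $\Hom_{E^e}(E,E)=k$. Let $C$ be the cone of the evaluation map
$$\Hom_{E^e}(E,E^e)\otimes E\longrightarrow E^e.$$
It is perfect, and $\Hom_{E^e}(E,C)=0$. So $F$ and $F'=A^e\otimes C$ generate $\Perf(B^e)$, and $\Hom(F,F')=0$.

The algebra $B^e$ is symmetric, so $\Hom(F',F)\simeq\Hom(F,F')^\vee=0$. Thus $\Perf(B^e)$ is the product of $\thick(F)$ and $\thick(F')$. Since $B^e$ is a block of $k[H\times H]$, it has no non-trivial central idempotent, and $F'=0$. Hence $\Theta$ is an equivalence.

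Comparing Grothendieck groups of perfect modules, $B^e$ has a single simple module, and so does $B$. So $B$ is Morita equivalent to a local algebra $B_0$. The monoidal equivalence $\cB(A)\simeq\cB(B_0)$ and Lemma~\ref{skolem} give $B_0\cong A$.
\end{proof}

\section{A converse to the finiteness hypothesis}

In this section $k=\F_p$ and degrees are cohomological. The method is that of depth, introduced for loop spaces by F\'elix, Halperin, Lemaire and Thomas \cite{FHLT}. For its use on free loop spaces of finite complexes, see \cite{FTV,DX}.

\begin{theor}\label{converse}
Let $X$ be a simply connected space such that $H_*(X;\F_p)$ has finite type. Then $H^*(\cL X;\F_p)$ is a finitely generated algebra if and only if $H_*(\Omega X;\F_p)$ is finite dimensional.
\end{theor}

In other words, the $p$-completion of such a space is the classifying space of a $p$-compact group exactly when its free loop space has Noetherian cohomology.

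\begin{proof}
Suppose that $H_*(\Omega X)$ is finite dimensional. Then $H^*(X)$ is finitely generated \cite{DW}. The Serre spectral sequence of $\Omega X\to\cL X\to X$ shows that $H^*(\cL X)$ is a finitely generated module over it.

Now suppose that $H^*(\cL X)$ is finitely generated. Consider the $E_\infty$-algebras
$$R=S^*(X),\qquad L=S^*(\cL X),\qquad W=S^*(\Omega X).$$
Evaluation and constant loops give maps $R\to L\to R$ whose composite is the identity. By the Eilenberg--Moore theorem, $W\simeq k\otimes_RL$.

As associative algebras, $R$, $L$ and $W$ have models which vanish in negative degrees and equal $k$ in degree zero. Let $M$ be a module over such a model. The sum of $M^{>j}$ and a complement to the coboundaries in $M^j$ is a submodule $M_{\geq j}$, with cohomology $H^{\geq j}(M)$. Choosing also a complement to the cocycles shows that a module with cohomology in a single degree is a sum of shifts of $k$. So every module of finite length lies in $\thick(k)$.

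{\it Step 1: $\Hom_L(k,L)\neq0$.} Let $K$ be the tensor product over $L$ of the cones of finitely many positive degree generators of $H^*(L)$. It has finite length, so it lies in $\thick(k)$ as well as in $\thick(L)$. It is non-zero because $k\otimes_LK\neq0$. If $\Hom_L(k,L)$ were zero, $\Hom_L(K,K)$ would be zero.

{\it Step 2: $H^*(\Omega X)$ is finitely generated.} Suppose that it is not. It is a connected commutative Hopf algebra of finite type, so $\Hom_W(k,W)=0$ by Lemma~\ref{hopf}. We have
$$W\otimes_LR\simeq k\otimes_RL\otimes_LR\simeq k.$$
Hence the $W$-module $W\otimes_Lk\simeq(W\otimes_LR)\otimes_Rk$ is a sum of shifts of $k$. It follows that
$$\Hom_L(k,W)\simeq\Hom_W(W\otimes_Lk,W)=0.$$

Each $L$-module $L\otimes_R(R/R_{\geq j})$ is a finite extension of shifts of $L\otimes_Rk\simeq W$. Since $H^1(X)=0$, the bar construction shows that $L\otimes_RR_{\geq j}$ has no cohomology in degrees less than $j$. So $L$ is the homotopy limit of the modules $L\otimes_R(R/R_{\geq j})$. We conclude that $\Hom_L(k,L)=0$, contradicting Step 1.

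{\it Step 3: every class of positive degree in $H^*(\Omega X)$ is nilpotent.} The algebra $H^*(X)$ is a quotient of $H^*(\cL X)$, so it is Noetherian. Hence $\operatorname{Tor}_s^{H^*(X)}(k,k)$ is finite dimensional for each $s$. The Eilenberg--Moore filtration of $H^*(\Omega X)$ is therefore an exhaustive filtration by finite dimensional subspaces. These subspaces are stable under the Steenrod algebra \cite[Section 8.7]{Sch}.

Let $x$ be a class of positive degree, assumed even if $p$ is odd. The powers $x^{p^i}$ are obtained from $x$ by Steenrod operations, so they lie in one of these subspaces. They therefore vanish for large $i$. When $p$ is odd, classes of odd degree have square zero.

By Steps 2 and 3, the commutative algebra $H^*(\Omega X)$ is generated by finitely many nilpotent classes. So it is finite dimensional.
\end{proof}

\section{Appendix: infinitely generated Hopf algebras}

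The vanishing of $\Ext$ in the following lemma is in essence contained in \cite{FHLT}. We include a proof in the form needed above.

\begin{lem}\label{hopf}
Let $W$ be an augmented dg algebra over $k=\F_p$. Suppose that $U=H^*(W)$ is the underlying algebra of a connected graded commutative Hopf algebra of finite type. If $U$ is not finitely generated, then $\Hom_W(k,W)=0$.
\end{lem}
\begin{proof}
By Borel's theorem \cite[Theorem 7.11]{MM}, $U$ is an infinite tensor product of non-trivial algebras on one generator. For each factor $C$, the space $\Ext_C(k,C)$ has dimension one. If $C$ is polynomial, it lies in homological degree $1$. If $C$ is finite dimensional, it lies in homological degree $0$ and in positive internal degree.

Write $U=U_m\otimes U_m'$, where $U_m$ is the product of the first $m$ factors. Since $U_m$ is Noetherian,
$$\Ext_{U_m}(k,U)\cong\Ext_{U_m}(k,U_m)\otimes U_m'.$$
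This is concentrated in homological degree $s_m$, the number of polynomial factors of $U_m$. It vanishes in internal degrees below $t_m$, the internal degree of $\Ext_{U_m}(k,U_m)$. Either $s_m$ tends to infinity, or almost all factors are finite dimensional and $t_m$ tends to infinity. In both cases, each bidegree of $\Ext_{U_m}(k,U)$ vanishes for large $m$.

The bar construction of $U$ is the union of those of the $U_m$. So the Milnor exact sequence gives $\Ext_U(k,U)=0$.

Finally, an Eilenberg--Moore resolution of $k$ over $W$ gives $\Hom_W(k,W)$ a complete and exhaustive filtration. Its spectral sequence has $E_2=\Ext_U(k,U)=0$. By the comparison theorem \cite[5.5.11]{We}, the complex is acyclic.
\end{proof}

\end{document}
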